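\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\begin{document}

\title{Convex Hulls and Finitely Presented\\ Tarski Monsters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a finite aspherical $2$--complex whose fundamental group is non-abelian and has only cyclic proper subgroups. Thus there is a finitely presented slender (Noetherian) group which is not virtually polycyclic, and the Tits alternative fails for groups with a finite classifying space. We obtain the group by killing finitely many loops in a small cancellation complex. The convex hull of these loops contains infinitely many further relators, which are written by a self-reproducing automaton.
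\end{abstract}

\section{Introduction}

Let $H$ be a subgroup of a hyperbolic group $G$. Mj, Scott and Swarup \cite{mss} study how the translates of the convex hull of $H$ meet, and obtain splittings of $G$ from sparse intersection patterns. Small intersections have a second classical use, which is that they allow one to kill $H$ without collapsing $G$. This is normally done when $H$ acts cocompactly on its hull, and the quotient is then hyperbolic. Here we do it for a finitely generated $H$ which is very far from cocompact. The quotient is finitely presented, but it behaves like a group defined by an infinite small cancellation presentation, and we can program the relators.

\subsection{Statement of Results}

A group is \textit{slender}, or Noetherian, if all its subgroups are finitely generated. These are the edge groups allowed in the JSJ theory of Dunwoody and Sageev \cite{ds}. Olshanskii \cite{ol79} constructed slender groups which are not virtually polycyclic. His examples are \textit{torsion-free Tarski monsters}, that is, non-abelian groups whose nontrivial proper subgroups are all infinite cyclic. They are infinitely presented, and Ivanov \cite[Problem 11.38]{kourovka} asked whether a finitely presented slender group must be virtually polycyclic. Our main result is:

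\medskip
\noindent\textbf{Theorem \ref{main}} There is a finite aspherical $2$--complex whose fundamental group $Q$ is a torsion-free Tarski monster.

\medskip
\noindent\textbf{Corollary \ref{cor}} The group $Q$ is finitely presented, slender and simple, and is not virtually polycyclic. It is non-amenable and has no non-cyclic free subgroup.
\medskip

Finitely presented non-amenable groups without non-cyclic free subgroups were found by Olshanskii and Sapir \cite{os} and by Lodha and Moore \cite{lm}. A recent preprint \cite{oai} constructs an infinite finitely presented periodic group. None of these groups has finite cohomological dimension. As far as we know, no finitely presented slender group other than the virtually polycyclic ones has been constructed before.

Higman's embedding theorem \cite{higman} derives an infinite list of relations from a finite one, using auxiliary generators. In a Tarski monster the list must also control the subgroups generated by the auxiliary generators. So the machine which writes the list has to survive the relations it writes. In Section \ref{hull} we build such a machine inside a small cancellation group. The construction combines the padding trick of Rips \cite{rips}, self-reproduction in the sense of von Neumann \cite{vn}, special cube complexes \cite{agol,hw08,shepherd}, and the affine actions of Danciger, Gu\'eritaud and Kassel \cite{dgk}. In Section \ref{cancel} we show that there is no collapse. That section adapts graphical small cancellation \cite{gromov,osajda} and Olshanskii's graded diagrams \cite{olbook} to a situation in which there are no intermediate hyperbolic quotients. In Section \ref{monster} we supply the program.

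\subsection{Closed maps}

Let $X$ be the complex of a finite $C'(1/100)$ presentation in which no relator is a proper power. Then $X$ is aspherical, $\pi_1X$ is torsion-free and hyperbolic, and two cells of $\wt X$ which meet do so in a single piece \cite{ls}. All distances are measured in $1$--skeleta.

A combinatorial map $Y\to X$ is \textit{closed} if it is locally injective on the $1$--skeleton and has the following property. If a path in $Y$ maps to at least $1/100$ of the boundary of a cell, then the whole cell lifts along this path. The next lemma is a standard kind of convexity statement; compare \cite{mw}.

\begin{lemma}\label{closed}
Let $Y\to X$ be closed, with $Y$ connected. Then $\wt Y$ embeds in $\wt X$ and contains every geodesic joining two of its vertices. If the endpoints of a geodesic $\gamma$ are within $d$ of $\wt Y$, then $\gamma$ lies in $\wt Y$ apart from end portions of length at most $C_Xd$, where $C_X$ depends only on $X$.
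\end{lemma}

\begin{proof}
Join the ends of $\gamma$ by geodesics $p,p'$ to the images of vertices $y,y'$ of $\wt Y$. Among all paths $q$ in $\wt Y$ from $y$ to $y'$ and all disc diagrams bounded by $\gamma,p,q,p'$, choose one with fewest faces, and then fewest edges. It is reduced, and only its four corners can have valence one. Suppress the vertices of valence two other than the corners. If there are $f\geq1$ faces, Euler's formula shows that there are at most $3f+5\leq8f$ arcs.

An arc between two faces is a piece. An arc shared by a face and $q$ is less than $1/100$ of the perimeter, as otherwise we could push $q$ across the face. At most half of the perimeter lies on $\gamma$. So a face with no edge on $p\cup p'$ has at least $50$ arcs, and there are at most $16f/50$ such faces. Hence $f\leq2(|p|+|p'|)$.

If $p$ and $p'$ are trivial, then $f=0$ and $q=\gamma$, which proves the first assertion. In general an edge of $\gamma$ which is on no face is identified with an edge of $p$, $p'$ or $q$. The second assertion follows from this and the first.
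\end{proof}

\subsection{Bridges}

Throughout the paper, $C$ without a subscript denotes various absolute constants.

Let $\Sigma$ be a compact connected planar surface, with a cell decomposition which has $a$ edges and whose faces have perimeter at most $t$, where $t\geq4$. Suppose that the boundary vertices are partitioned into $k$ arcs, called \textit{sides}, with at least two on each boundary circle. A side is \textit{straight} if distances along it exceed distances in $\Sigma$ by at most $2$. A \textit{bridge} is an edge path joining two different sides, and its endpoints are its \textit{feet}.

\begin{lemma}\label{bridges}
Let $n\geq1$ be an integer and $\Delta=100nt$. There is a non-crossing family of bridges of length at most $\Delta$ such that all but $Ca/n$ of the vertices of straight sides lie within $\Delta$, along their side, of a foot.

For each of these vertices choose a bridge with a nearest foot, and say that the vertex is \emph{attached} to the side at its other end. Then at most $\ell+Ck\Delta$ vertices are attached to any given set of sides of total length $\ell$.
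\end{lemma}

\begin{proof}
Choose a forest of shortest paths from the vertices to $\partial\Sigma$. Each edge whose ends lead to different sides extends through the forest to a bridge. These bridges do not cross, and we keep those of length at most $\Delta$. Let $x$ lie on a straight side. Suppose that a path of length at most $10nt$ joins $x$ to another side. The first edge of it whose ends lead to different sides gives a bridge of length at most $10nt$, with a foot within $20nt$ of $x$. So it suffices to count the vertices $x$ for which there is no such path. Call them remote.

Let $x$ be remote and $\rho\in\{t,2t,\ldots,nt\}$. Let $U$ be the mod $2$ sum of the faces which meet the ball of radius $\rho$ about $x$. The edges of $\partial U$ in $\partial\Sigma$ form arcs of the side of $x$, one of which contains $x$. So the other edges of $\partial U$ form a chain with an odd number of endpoints on either hand of $x$, and contain a path from one hand to the other. The vertices of this path have distance from $x$ in $(\rho,\rho+t]$, and by straightness it has at least $2\rho$ edges. Summing over $\rho$, we find $n^2t$ edges within $2nt$ of $x$. These balls are disjoint for remote vertices which are on different sides or are $5nt$ apart along one side. Hence there are at most $10a/n$ remote vertices.

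By Euler's formula the bridges fall into at most $Ck$ classes of parallel arcs. The feet of a class span an arc on each of two sides, and different classes span arcs with disjoint interiors. A span on a straight side exceeds the opposite span by at most $2\Delta+2$. This gives the last assertion.
\end{proof}

\section{A programmable convex hull}\label{hull}

A path in a complex mapping to $X$ is called \textit{geodesic} if its label is a geodesic word in $\pi_1X$. The following theorem contains all that the later sections use from this one.

\begin{theorem}\label{machine}
Let $1/\lambda$ be a large integer. There are
\begin{itemize}
\item a finite $C'(1/100)$ presentation complex $X$, without proper powers, of a group $G$ with two distinguished generators $x_1,x_2$ which do not commute;
\item positive integers $J$, $\mu\geq3$ and $C_G$;
\item a decidable set of \emph{forbidden} words, containing a power of every nonempty word;
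\end{itemize}
with the following property. Let $\Pi$ be a program which from time to time prints nonempty cyclically reduced words in $x_1,x_2$, and let $j_0\geq\max(J,|\Pi|)$. Then there is a closed map $Y\to X$, where $Y$ is a mapping telescope of finite graphs which retracts by deformation to its lowest level and is computable from $\Pi$ and $j_0$. For each printed word, $Y$ contains an \emph{output circle} with that label.

For each \emph{stage} $j=j_0,2j_0,4j_0,\ldots$ there is a subgraph $M_j$ of $Y$, with a class of geodesics called \emph{hard} which is closed under taking subpaths. Writing $S_j=\mu j$, we have:
\begin{enumerate}
\item[(Y1)] Two geodesics in $M_j$ and $M_{j'}$ with the same label, of length at least $\lambda\min(S_j,S_{j'})$, coincide. In particular $j=j'$.
\item[(Y2)] No geodesic in $M_j$ of length at most $2S_j$ has a forbidden label.
\item[(Y3)] Let $\sigma\subset\wt Y$ be a lift of a hard path of stage $j$, and let $\gamma$ be a geodesic of $\wt X$ whose endpoints are within $d$ of those of $\sigma$. After $C_G(d+1)$ edges are deleted from each end, $\gamma$ lies in $\wt Y$ and projects into $M_j$.
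\item[(Y4)] Call a loop in $Y$ \emph{tight} if it is essential, is shortest in its free homotopy class, and does not run all the way round an output circle. A tight loop is a concatenation of \emph{segments} and \emph{gaps}, each of which has a stage. A segment of stage $j$ is hard and has length between $S_j$ and $2S_j$. A gap of stage $j$ has length at most $3S_j$. In each stage the number of gaps is at most $\lambda$ times the number of segments. If there is a segment of stage $j$, there are at least $1/\lambda$ segments of stage $j$ or $j/2$.
\item[(Y5)] The segments and gaps of stage at most $n$ lie in a computable initial part $Y_n$ of the telescope with at most $2^{C_Gn}$ vertices.
\end{enumerate}
\end{theorem}

Each stage will be a finite cover, of large girth, of a padded space-time diagram of an automaton. The automaton draws the first level of the next stage, together with the output circles, and then stops.

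\subsection{The frame}

Fix a one-dimensional cellular automaton of radius one, the \textit{timer}, which counts down a binary number. We require the following for all large $m$ and all $T_0\leq2^{m/2}$. There is an initial configuration on $\Z/m$, computable in polynomial time, from which cell $0$ first enters a state \textit{stop} at a time $T\in[T_0,m^2T_0]$, and no other cell ever enters it.

A \textit{site} of level $n\geq0$ is a pair $x=(i,z)$ with $i\in\Z/m$ and $z\in\{0,\ldots,n+2\}^8$. Its \textit{public state} records the state of cell $i$ of the timer at time $n$, and which coordinates of $z$ equal $0$ or $n+2$. The \textit{parent} of a site $x$ of level $n+1$ is the site of level $n$ obtained by replacing each coordinate $z_r$ by $\min(z_r,n+2)$. Let $N(x)$ consist of the parent and its neighbours in that level. All sites of level $0$ are \textit{present}, and a later site $x$ is present if all sites of $N(x)$ are present and not stopped. Thus all sites up to level $T$ are present, and none above level $T+m$.

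The \textit{frame} $Z$ is a $2$--complex whose vertices are the present sites. It has the following labelled edges.
\begin{itemize}
\item At each site there are loops labelled $c_1$ and $c_2$, and a loop labelled by the public state.
\item Neighbouring sites in one level are joined by an edge, labelled by one of the nine coordinate directions.
\item A \textit{vertical} edge goes to each site from its parent, labelled by the displacement $\epsilon\in\{0,1\}^8$.
\end{itemize}
Let $e$ be a non-vertical edge from $x$ to $x'$, above level $0$. Its \textit{support} is $N(x)\cup N(x')$. Its \textit{type} consists of the support up to translation, with its public states and with the two parents marked, together with the labels of $e$ and of the vertical edges below it. There are finitely many types, as $m$ and $T_0$ vary.

We attach one cell along $e$, these two vertical edges, and a \textit{bottom path} determined by the type. The bottom path makes $10^4$ circuits of a fixed tour of all the sites of the support, and then goes to the parent of $x'$. At each visit to a site it traverses the state loop and then a \textit{run}, which is a positive word in $c_1,c_2$. We give the runs of a cell equal lengths, to within one, so that every cell has the same perimeter $L$. For the runs of all the types we use disjoint subwords of an initial part, of length $O(L)$, of
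\[c_1c_2\,c_1c_2^2\,c_1c_2^3\cdots.\]
A subword $c_1c_2^lc_1$ determines its position, so all pieces are shorter than some $\kappa=O(\sqrt L)$.

Choose primes with $q_1>10^4$, $q_2>10q_1$ and $q_3>q_2$, with $q_1$ so large that every run is longer than $L/q_1$. Then take $L$ to be a multiple of $2q_1q_2q_3$ so large that $L>1000\kappa q_3^2$. Let $X_0$ be the presentation complex with these letters and relators, and $G_0=\pi_1X_0$.

The map $Z\to X_0$ is closed. Indeed, a path which reads $1/300$ of a relator makes a full tour. So it visits a translate of the support, with the right public states. The sites $x$ and $x'$ above this translate are then present, and the edge between them has the given type.

\subsection{Walls}

Let $r\in\{q_1,q_2,q_3,2q_1,2q_2\}$. Relate two edges of a cell of $\wt X_0$ if their positions differ by a multiple of $L/r$. An \textit{$r$--wall} is a class of the equivalence relation so generated. (The case $r=2$ would give the walls of Wise \cite{wise}.) The $q_\nu$--walls are the \textit{odd} walls of \textit{family} $\nu$, and the others are \textit{even}. An even wall meets each cell in an even number of edges, so it is the coboundary of a partition of the vertices.

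\begin{lemma}\label{walls}
\begin{enumerate}
\item Wall stabilizers are quasiconvex, and each odd family is a single $G_0$--orbit.
\item Odd walls of different families have trivially intersecting stabilizers. If both contain a given edge of a geodesic, at most one contains an edge more than $10L$ further along it.
\item Vertices at distance $\ell$ are separated by at least $\ell/10L-1$ even walls.
\end{enumerate}
\end{lemma}

\begin{proof}
Two edges of a wall are joined by a gallery $e_0,R_1,e_1,\ldots,R_n,e_n$, in which $e_{l-1}$ and $e_l$ are distinct related edges of $R_l$, and $R_l\neq R_{l+1}$. Glue consecutive cells along their common pieces to form a ladder. In the ladder a reduced path of length $3\kappa$ has $\kappa$ consecutive edges on one cell, so the ladder is closed. By Lemma \ref{closed} it embeds convexly. Consequently unrelated edges of a cell lie in distinct walls, and a geodesic from $e_0$ to $e_n$ follows each $R_l$ for at least $L/r-3\kappa$ edges. A wall is therefore quasiconvex, and its stabilizer acts on it with finitely many orbits.

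Each class of edges of a cell meets every run. Some class contains both $c_1$ and $c_2$, as otherwise two runs would share a long subword. Every letter occurs in a relator, so each odd family is a single orbit. This proves (1).

If either assertion of (2) failed, Lemma \ref{closed} would give a geodesic of length $10L$ lying in ladders of both walls. These ladders would have three consecutive cells in common. In the middle cell, nonzero multiples of $L/q_\nu$ and $L/q_{\nu'}$ would differ by at most $2\kappa$ modulo $L$. This is impossible.

For (3), divide a geodesic $\gamma$ into stretches of length $10L$. In each stretch we find an even wall which $\gamma$ crosses an odd number of times, and only in that stretch. If the $2q_1$--wall through the middle edge is crossed only once, we use it. Otherwise there is a cell $R$ which meets $\gamma$, within the stretch, in a path of length $l\in[L/2q_1-3\kappa,L/2]$. For $\nu=1$ or $2$, the distance from $l$ to $(L/q_\nu)\Z$ is at least $L/2q_1q_2$. This distance is the number of $2q_\nu$--walls which $\gamma\cap R$ crosses an odd number of times. If $\gamma$ crosses such a wall elsewhere, the gallery leaves $R$ within $2\kappa$ of an end of $\gamma\cap R$. This excludes at most $10\kappa$ walls.
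\end{proof}

By (1) and (3), $G_0$ acts properly and cocompactly on the CAT(0) cube complex dual to the even walls \cite{sageev,hrw}. By Agol's theorem \cite{agol} the action is virtually special. We use two consequences.

First, by \cite{hw08}, a subgroup of finite index embeds in a right-angled Coxeter group $\Gamma$, and the cube complex embeds convexly and equivariantly in the Davis complex of $\Gamma$. So each even wall has a \textit{kind}, which is a generator of $\Gamma$, and crossing walls have distinct commuting kinds. Each vertex $v$ of $\wt X_0$ gives an element $g_v\in\Gamma$, and $|g_v^{-1}g_{v'}|$ is the number of even walls separating $v$ and $v'$. In particular $G_0$ is linear over $\Z$.

Second, let $K_\nu$ be the stabilizer of an odd wall of family $\nu$. These subgroups are quasiconvex, and conjugates of different ones intersect trivially. By a theorem of Shepherd \cite[Theorem 1.6]{shepherd}, extending work in \cite{hw12}, there are a normal subgroup $G'$ of finite index and homomorphisms $\pi_\nu:G'\to K_\nu$ with the following property. The map $\pi_\nu$ is the identity on $K_\nu\cap G'$, and is trivial on $gK_{\nu'}g^{-1}\cap G'$ for all $g\in G_0$ and $\nu'\neq\nu$. We shrink $G'$ so that it embeds in $\Gamma$ as above, and put $X'=G'\backslash\wt X_0$.

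\subsection{An affine action}

We need vertex labels from which every geodesic can read off a real parameter. We use the action of \cite{dgk} modulo the integers. The use of a real parameter to prevent periodicity recalls Kari's tiles \cite{kari}.

Let $s_1,\ldots,s_d$ be the generators of $\Gamma$. Represent $s_h$ by the matrix which differs from the identity only in row $h$. This row has $-1$ on the diagonal, a variable $t$ in the columns of the generators not commuting with $s_h$, and $0$ elsewhere. The representation preserves the symmetric form with $2$ on the diagonal, $-t$ at non-commuting pairs, and $0$ elsewhere. If $P$ is the adjugate of this form, then $gPg^T=P$ for $g\in\Gamma$. For $t\geq2$ each column of $g$ has entries of one sign \cite[Proposition 4.2.5]{bb}.

Fix a large integer $t$ for which $P$ is invertible, and write $\dot g$ for the derivative in $t$. Then $\Gamma$ acts linearly, over $\Z$, on pairs consisting of a $d\times d$ matrix and a scalar:
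\[g(A,\theta)=(gAg^T+\theta\,\dot gPg^T,\ \theta).\]
Note that $s_h$ changes only row $h$ and column $h$ of $A$.

\begin{lemma}\label{drift}
There is $C_\Gamma$ such that $|\theta|\,|g|\leq C_\Gamma$ whenever all entries of $(A,\theta)$ and of $g(A,\theta)$ lie in $[-1,1]$.
\end{lemma}

\begin{proof}
If $g(A,\theta)=(A',\theta)$, then $A'P^{-1}g-gAP^{-1}=\theta\dot g$. So it suffices to show that $\|\dot g\|/\|g\|$ grows at least linearly in $\ell=|g|$. Let $\mathbf 1$ be the vector of ones. By the sign property, the largest entry of $g^T\mathbf 1$ in absolute value bounds all entries of $g$.

Compute $g^T\mathbf 1$ by applying the transposed letters of a reduced word one at a time. A step with letter $s_h$ changes the sign of coordinate $h$, and adds $t$ times its old value to each non-commuting coordinate. Let $z_n$ be this old value at step $n$, regarded as a polynomial in $t$. If the same letter last occurred at step $p$, then
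\[z_n=-z_p+t\sum z_l,\]
summed over the steps $l$ between $p$ and $n$ whose letters do not commute with it. For a first occurrence, replace $-z_p$ by $1$ and sum over all earlier non-commuting steps.

Write $f\succeq f'$ if $f-f'$ has non-negative coefficients in powers of $t-2$. We claim that $z_n\succeq1$, and that $z_n\succeq(t-1)z_l$ for every earlier non-commuting step $l$. This is clear by induction for a first occurrence. Otherwise the sum is nonempty, since the word is reduced, and each of its terms is $\succeq z_p$. So $z_n\succeq(t-1)\sum z_l$. As $z_p\succeq z_l$ for the non-commuting steps $l<p$, the claim follows.

Choose $n$ to maximize $z_n(t)$. No later letter fails to commute with letter $n$, so $-z_n$ is an entry of $g^T\mathbf 1$. Some letter occurs at least $\ell/d$ times, so $z_n(t)\geq(t-1)^{\ell/d-1}$, whereas $z_n(3)\leq4^\ell$. Since $\log z_n$ is a convex function of $\log(t-2)$,
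\[\frac{(t-2)\dot z_n(t)}{z_n(t)}\geq\frac{\log z_n(t)-\log z_n(3)}{\log(t-2)}\geq\frac{\ell}{2d}-1,\]
provided $t-2\geq4^{2d}$. This gives the required growth.
\end{proof}

\subsection{Covers, shades and colours}

Put $\Lambda=300/\lambda^2$. Let $\rho$ be a faithful integral representation of $G_0$ which contains the one induced from the above action of $G'$. Let $\rho_\nu$ be induced from $\rho\circ\pi_\nu$. For a large integer $c$, let $N_j$ be the subgroup of $G'$ on which $\rho,\rho_1,\rho_2,\rho_3$ are all trivial modulo $2^{cj}$. It is normal in $G_0$, and its index divides $e_02^{O(j)}$ for a fixed integer $e_0$. Put $\wh X_j=N_j\backslash\wt X_0$. Let $\mathcal W_j$ be the set of $N_j$--orbits of odd walls, which we call the walls of $\wh X_j$. From now on $j$ is large.

\begin{lemma}\label{covers}
Essential loops in $\wh X_j$ are longer than $\Lambda j$. Distinct odd walls which meet a path of length $j$ in $\wt X_0$ are distinct in $\mathcal W_j$. Distinct edges of $\wh X_j$ with the same image in $X'$ share at most one wall.
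\end{lemma}

\begin{proof}
Matrix entries grow at most exponentially in word length. So if $c$ is large, a congruence modulo $2^{cj}$ between matrices of elements of length $O(j)$ is an equality. This gives the first assertion.

For the second, suppose that $g\in K_\nu N_j$ has length $O(j)$. We must show that $g\in K_\nu$. After multiplying by one of finitely many elements of $K_\nu$, we may assume that $g\in kN_j$ with $k\in K_\nu\cap G'$. Then $\rho(g)\equiv\rho(k)=\rho(\pi_\nu k)\equiv\rho(\pi_\nu g)$. Hence $g=\pi_\nu g\in K_\nu$.

For the third, it suffices to consider $k,k'\in G'$ which stabilize walls of families $\nu\neq\nu'$ and agree modulo $N_j$, and to show that $k\in N_j$. We have $\rho_\nu(k)\equiv\rho_\nu(k')=1$. One block of $\rho_\nu(k)$ is conjugate to $\rho(k)$, so $\rho(k)\equiv1$. The other two representations are trivial on $k$.
\end{proof}

\noindent\textbf{Shades.} For a constant $C_0$ to be fixed in a moment, put
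\[\theta_j=2^{-j}\big\lfloor2^j(\sqrt2-1+4C_0/j)\big\rfloor.\]
The pair $g_v^{-1}(0,\theta_j)$, taken modulo $1$, depends only on the image of $v$ in $\wh X_j$. Divide $[0,1)$ into equal half-open intervals of length $\eta$. The \textit{shade} of $v$ lists the intervals which contain the entries of this pair. An edge transforms the pair by an element of $\Gamma$ which depends only on its image in $X'$. We take $\eta$ so small that these finitely many elements and their inverses send pairs with entries less than $\eta$ in absolute value to pairs with entries less than $1/2$.

\begin{lemma}\label{shades}
For a suitable $C_0$ the following hold.
\begin{enumerate}
\item If $j'\geq2j$, no geodesics of length $j$ in $\wh X_j$ and $\wh X_{j'}$ have the same image in $X'$ and the same shades.
\item Suppose that a geodesic in $\wh X_j$ of length at most $\Lambda j$ repeats a sequence $h$ of edges of $X'$ and shades $N$ times. Then $N$ is bounded by a computable function of $h$, independently of $j$.
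\item The shades round a cell are determined by its image in $X'$ and the shades on any subpath of length $L/300$, by a rule independent of $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider two paths with the same image and shades, and subtract their pairs, using representatives in $[0,1)$. The differences have entries less than $\eta$. They transform along the path by the real action, because the discrepancy at each step is integral and less than $1$. By Lemmas \ref{walls}(3) and \ref{drift}, the two parameters differ by at most $C_0/j$ if the paths are geodesics of length $j$. This defines $C_0$ and proves (1).

In (2), write $h$ also for the element of $\Gamma$ which acts along one period, and put $c(h)=\dot hPh^T$. This element has infinite order. By Lemma \ref{drift} it fixes no real pair with $\theta\neq0$. So we can compute an integral functional $f$ on matrices which is invariant under $A\mapsto hAh^T$ and has $f(c(h))\neq0$. Let $A_0,\ldots,A_N$ be the matrices at the ends of the periods, with entries in $[0,1)$. Comparing the path with its shift, we see that the numbers $f(A_{n+1}-A_n)$ are all equal. So they are $O(1/N)$, and they are congruent to $\theta_jf(c(h))$ modulo $1$. As $j\geq N/\Lambda$, it follows that $\sqrt2f(c(h))$ is within $O(1/N)$ of an integer. The implied constant is computable from $h$, and this bounds $N$.

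For (3), the side of an even wall on which a vertex of the cell lies is periodic, with period $L/q_1$ or $L/q_2$. Since $q_2>10q_1$, any two even walls through the cell show all four combinations of sides on each subpath of length $L/300$. In particular they cross, so their kinds are distinct and commute. It follows that entry $(h,h')$ of the matrix depends only on the sides of the walls of kinds $s_h$ and $s_{h'}$ through the cell, of which there are at most two. Every value of this entry is therefore seen on the subpath.
\end{proof}

\noindent\textbf{Colours.} Put $m=2^j$. On the sites $(i,z)$ of level $n$, with $0\leq i<m$, consider the ten functions
\[i,\quad i+z_1,\ \ldots,\ i+z_8,\quad i+n.\]
Let $0\leq e\leq m$, and call the elements of $\mathcal W_j\times\Z/(m+e)$ \textit{variables}. Let $\wh Z_j$ be the pullback of $\wh X_j\to X_0$ to a frame with this value of $m$. A geodesic of length $j$ in $\wh Z_j$ and one of the ten functions give a \textit{reading}. This is the sequence of $3j$ variables which lists, for each edge, its three walls paired with the value of the function at its initial site.

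A reading is determined by the path in $\wh X_j$, the function, and the starting values of $i$ and of the function. We allow all choices of these data, so there are $2^{O(j)}$ readings, however tall the frame is. Call two readings \textit{distant} if, in the places where they differ, the first has at least $j/20L$ distinct variables.

\begin{lemma}\label{colours}
There is a fixed finite set of colours such that, for each $e$, one can compute in time $2^{O(j)}$ a colouring $\chi_e$ of the variables under which distant readings have different colour sequences.
\end{lemma}

\begin{proof}
With $q$ colours chosen at random, two distant readings agree with probability at most $q^{-j/40L}$. If $q$ is large, the expected number of agreeing pairs is less than $1$. Colour the variables one at a time, keeping the conditional expectation below $1$.
\end{proof}

\subsection{The automaton}

Let $B$ be an integer, to be fixed below. In stage $j$ we use the frame with $m=2^j$ and $T_0=m^B$. Each wall $w\in\mathcal W_j$ has a \textit{private state} at each site. It consists of:
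\begin{itemize}
\item a bit recording whether $i=m-1$;
\item the colours $\chi_e(w,f+u)$, for each of the ten function values $f$ at the site and all $0\leq u\leq e\leq B+2$;
\item one square of the nine-dimensional tape of a fixed Turing machine, with the state of the head if the head is there.
\end{itemize}
At level $0$ the circle $z=0$ holds $\Pi$, $j_0$ and a binary name of $w$, the rest of the tape is blank, and the head is at the origin. New squares are blank.

The private state at $x$ is a fixed function of $\epsilon$ and the private states of the same wall on $N(x)$. For the colours this is seen as follows. Passing from the parent increases $f$ by $0$ or $1$. If it increases and $i<m-1$, we copy from the neighbour $i+1$ of the parent. If it increases and $i=m-1$, the parent holds all the required values but the last, and its neighbour $0$ holds the last.

The \textit{full letter} of an edge of $\wh Z_j$ consists of its image in $X'$, the shades of its endpoints, and the private states of its three walls at its initial site. Level $0$, labelled by full letters, is the \textit{seed} $P_j$. The letters which can occur in a seed form a finite set, which depends on $B$ but not on the Turing machine.

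Let $y_1,y_2$ be new \textit{wire letters}. Choose positive words $\phi(y_1),\phi(y_2)$ in them, of the same length $k$ divisible by $2e_0$, such that $\phi(y)$ begins and ends with $y$. Also choose positive words $\psi(s)$ of the same length $k'$, one for each seed letter $s$ and for $s=x_1,x_2$. We require that a subword occurring in two positions among all these words be shorter than $1/1000$ of each word containing it. We can fix $\phi$ first, and later take $k'$ as large as we please.

Let $O_j$ be a union of circles labelled by the words which $\Pi$ prints in its first $j$ steps and which belong to no earlier stage. Their total length is at most $j$. Replace each edge of $P_{2j}\sqcup O_j$ by its $\psi$--word and fold, to obtain a graph $\Theta_0$. Only short ends of the words fold, so this is a homotopy equivalence. Let $\Theta_{l+1}$ be the subdivision of $\Theta_l$ obtained by replacing each edge by its $\phi$--word.

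We draw $\Theta_0$ in $\Z^8$ with all edges of equal length. Number its vertices $1,\ldots,n$, and number its edges by integers at most $n'$, where $2(n+n'+2)$ is a power of $k$. There are four sorts of half-edge, according to letter and orientation, and each sort occurs at most once at a vertex. Suppose that a half of edge $e$ has sort $a$ and starts at vertex $v$, and that the other half has sort $a'$. Draw it by starting at $(v,n-v,0,\ldots,0)$ and making
\[1,\quad e,\quad n'-e,\quad n-v,\quad v,\quad1\]
steps in the directions $2+a$, $7$, $8$, $1$, $2$, $2+a'$ respectively. The two halves end at the same point. An interior point of a half determines $a$ and either $v$ or $e$, so the drawing is embedded.

Scale the drawing by a power $E=2^{O(j)}$ of $k$ which exceeds $\Lambda j$ and is divisible by $[G_0:N_j]$. It is now a copy of $\Theta_h$ for some $h=O(j)$. Place it in the stopped sites $(0,z)$ of level $T$. The $E$-th power of each direction letter lies in $N_j$, so the drawing lifts homeomorphically to $\wh Z_j$. Fix such a lift $D_j$.

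The Turing machine computes $D_j$. For each edge of $D_j$ in the wall $w$, it writes a flag on the initial site, giving the image of the edge in $X'$ and its oriented wire letter. Then it halts. By Lemma \ref{covers}, an edge which starts at a stopped site belongs to $D_j$ exactly when all three of its walls have flagged it.

All the objects involved have size $2^{O(j)}$, and can be computed in time $2^{O(j)}$ by Lemma \ref{colours}. Changing $B$ or $\psi$ alters these bounds only by constant factors. \textit{We may therefore fix $B$ so that the machine halts within $m^B$ steps for all large $j$}, whatever $\psi$ is. For the same reason we may fix an integer $M\geq16$ with
\begin{equation}\label{M}
2(h+1)(2k+1)+2j\leq Mj
\end{equation}
for all large $j$. We then choose $\psi$ with $k'\geq1000M$, and finally the machine.

\subsection{Proof of Theorem \ref{machine}}

Label the edges of $D_j$ by their wire letters. Label the other edges of $\wh Z_j$ by their full letters, and let $M_j$ be their union. Above $D_j=\Theta_h$ attach the mapping telescope of
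\[P_{2j}\sqcup O_j\to\Theta_0\to\cdots\to\Theta_h,\]
with vertical edges labelled by a new letter $\tau$. We call this the \textit{tower} of stage $j$. Identify its top copy of $P_{2j}$ with level $0$ of $\wh Z_{2j}$. The union of all stages and towers is $Y$. Finally spell each full letter as a word of length $M$ in its own new generators, and subdivide edges accordingly. Let $X$ have as relators the labels of all cells arising in this way, for all $\Pi$ and $j_0$. There are finitely many. Put $\mu=3M/\lambda$. Property (Y5) and the description of $Y$ as a telescope are clear.

\medskip\noindent\textit{Small cancellation and closedness.} Take $1/100$ of the label of a cell of some $\wh Z_j$. It contains $L/300$ consecutive full letters. They determine the cell of $X'$ and the position in it. By Lemma \ref{shades}(3) they determine all the shades. They include a complete run at each site of the support, and each run meets every odd wall through the cell. So they determine the private states of all these walls on the support. The local rule then determines the label of the top edge, including whether it is a wire letter. Thus the whole label is determined. Since $Z\to X_0$ is closed, any path in $Y$ with this label lies on a cell with this label.

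A relator of a tower shares at most one full or wire letter in a row with a relator of the first kind. Tower relators have short overlaps with each other by the choice of $\phi$ and $\psi$. A path which reads $1/100$ of a tower relator has a long subpath in one of the words making up some $\Theta_l$, and so lies on the corresponding cell. Hence $X$ is $C'(1/100)$ without proper powers, and $Y\to X$ is closed. The relators are long, so $x_1$ and $x_2$ do not commute.

\medskip\noindent\textit{(Y1) and (Y2).} A geodesic in $M_j$ which consists of whole letters is also geodesic for $G_0$, by Lemma \ref{closed} applied to $\wh Z_j\to X_0$. So (Y2) follows from Lemma \ref{shades}(2), on forbidding a sufficiently high computable power of each word.

In (Y1), Lemma \ref{shades}(1) gives $j=j'$. Take corresponding subpaths of $j$ whole letters. They have the same colours, so no two corresponding readings are distant. Call a wall through an edge of the first path \textit{final} there if it does not occur more than $10L$ edges later. By Lemmas \ref{walls}(2) and \ref{covers}, two of the three walls through each edge are final. A given wall is final at no more than $10L+1$ edges.

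If the two paths differed in $\wh X_j$, then at each edge some final wall would differ, by Lemma \ref{covers}, and the readings would be distant. If they started with different values of $i$, their readings for the function $i$ and $e=0$ would differ everywhere, and so be distant. In the same way, the starting values of each $z_r$ and of $n$ agree modulo $m+e$ for $0\leq e\leq B+2$. These values are at most $2m^{B+2}$, and for large $j$ the least common multiple of the moduli is greater than this. So the paths coincide.

\medskip\noindent\textit{(Y3).} Let $\wt X$ have $\delta$--thin triangles, and put $\delta'=2\delta+2$. Let $U_j$ be the set of vertices of $\wh Z_j$ within $\delta'$ unsubdivided edges of $D_j$. A geodesic in $M_j$ is \textit{hard} if its interior misses $U_j$ and the edges spanned by $U_j$. The part of $Y$ from stage $j$ onwards is itself closed. By Lemma \ref{closed}, the middle of $\gamma$ lies in a lift of this part. It is also within $2\delta$ of $\sigma$, so by convexity it does not reach $D_j$.

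\medskip\noindent\textit{(Y4).} Let $\gamma$ be tight. A maximal subpath made of wire letters, $\tau$--edges and output edges is a \textit{wire passage}. It cannot descend and then ascend, as it could be shortened by staying on the upper level. Its horizontal parts have length at most $2k$ in $\Theta_l$ for $l\geq1$, at most $2k'$ in $\Theta_0$, and at most $j$ in $O_j$. So it is not all of $\gamma$, and by (\ref{M}) it has length at most $Mj$.

Consider a path in $\wh Z_j$ with $\ell\leq\Lambda j/10$ unsubdivided edges and both ends on $D_j$. Its ends are at $\ell^1$--distance at most $8\ell<E$ in $\Z^8$. So they lie on equal or adjacent edges of the scaled lattice, and are joined in $D_j$ by at most $8\ell$ edges. The two paths are homotopic, by Lemmas \ref{covers} and \ref{closed}.

Now let a subpath of $\gamma$ in $M_j$ have $\ell\leq\Lambda j/20$ letters and both ends in $U_j$. Since $\gamma$ is shortest, $M\ell\leq8(\ell+2\delta')+2M\delta'$, so $\ell\leq6\delta'$. If both ends are on $D_j$, then $\ell=0$. Thus within $M_j$ the visits of $\gamma$ to $U_j$ come in clusters of at most $6\delta'$ letters, which are more than $\Lambda j/20$ letters apart.

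Delete the wire passages and the clusters. Each remaining subpath in $M_j$ is \textit{long}, meaning that it has more than $\Lambda j/20$ letters, unless both its ends are on the seed. (If nothing is deleted, use Lemma \ref{covers}.) Cut each remaining subpath of length at least $S_j$ into segments. A long one gives at least $2/\lambda$ segments. What is left of $\gamma$ forms the gaps. A gap consists of clusters and at most two wire passages from one stage $j$, and at most one path shorter than $S_{2j}$ with ends on $P_{2j}$. It has length at most $3S_j$ and adjoins a long subpath of stage $j$. We give it stage $j$. The assertions of (Y4) follow. \ \rule{0.5em}{0.5em}

\section{Cancellation over the hull}\label{cancel}

Fix $\lambda$ small compared with the reciprocals of the finitely many absolute constants in this section. Take $X$ and $Y$ from Theorem \ref{machine}. Let $w_1,w_2,\ldots$ be a finite or infinite list of cyclically reduced words, each supplied with positive integers $r_i$ and $c_i$. Let $Q$ be the quotient of $G$ by these words and the labels of all loops in $Y$.

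\subsection{Reduced diagrams}

We consider diagrams on a disc, an annulus or a sphere. There are three sorts of face. The \textit{$G$--faces} have \textit{cost} $0$. A \textit{main face} has its boundary mapped to a loop in $Y$, and costs its perimeter. A \textit{$w_i$--face} costs $c_i$. The \textit{rank} of a diagram is the largest $i$ for which it has a $w_i$--face, or $0$ if there is none. Its \textit{complexity} is the pair (cost, number of faces), ordered lexicographically. A \textit{quadrilateral} is a disc subdiagram with two \textit{long sides} and two \textit{ends}. Its boundary may touch itself.

Put $m_0=S_{j_0}$ and $m_i=\lfloor\lambda|w_i|\rfloor$. Cut the circle $\Omega_i$ labelled $w_i$ into segments of length between $m_i$ and $2m_i$. These have \textit{size} $m_i$. Segments and gaps of stage $j$ have size $S_j$.

Let $r_0$ be the greatest length of a relator of $G$. Put $K_{-1}=6r_0$, $K_i=3K_{i-1}$ and $R_i=\Phi(r_i,K_{i-1})$. Here $\Phi$ is the computable function of Lemma \ref{count}, which depends only on $G$ and $\lambda$. We take $j_0$ so large that $m_0\geq R_0/\lambda$.

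A word $u$ is \textit{$i$--trivial} if it bounds a diagram of rank less than $i$ with at most $n=K_{i-1}|u|$ edges, whose main faces map to $Y_n$. This is decidable, given $w_1,\ldots,w_{i-1}$. A word is \textit{$r$--repetitive} if each of its subwords of length $r$ contains a forbidden word. We assume the following for each $i\geq1$.
\begin{enumerate}
\item[(W1)] We have $r_i>m_{i-1}$ and $m_i\geq R_i/\lambda$, and all powers of $w_i$ are $r_i$--repetitive.
\item[(W2)] If $\alpha$ is a reduced path in $\Omega_i$ and $\beta$ is a word with $|\beta|<|\alpha|\leq2m_i$, then $\alpha\beta^{-1}$ is not $i$--trivial.
\item[(W3)] Let $\alpha,\beta$ be reduced paths in $\Omega_i$ of length at most $2m_i$, with $|\alpha|\geq\lambda m_i$. Suppose that $p\alpha p'\beta^{-1}$ is $i$--trivial, where $|p|,|p'|\leq R_i$. Then $\alpha$ and $\beta$ run in the same direction. Moreover $pq^{-1}$ bounds a diagram of rank less than $i$ and cost less than $c_i$, for some path $q$ in $\Omega_i$ from the start of $\beta$ to the start of $\alpha$.
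\item[(W4)] Let $k_G$ be the number of generators of $G$. The program $\Pi$ prints one word $o_i$ for each $w_i$ with $i>k_G$, and nothing else. The word $o_i$ is freely equal to a product of conjugates of relators, of total cost less than $|o_i|$. One of these relators is $w_i$ and the others have smaller rank.
\end{enumerate}

A diagram is \textit{reduced} if it satisfies:
\begin{enumerate}
\item[(R1)] There is no cancelling pair of $G$--faces, and every main face is bounded by a tight loop.
\item[(R2)] Suppose that a quadrilateral of $G$--faces has its long sides on distinct main segments of sizes $m\leq m'$, and ends of total length $d$. Then its long sides are shorter than $\lambda m+5C_G(d+1)$.
\item[(R3)] Suppose that a quadrilateral with $i$--trivial boundary has its long sides on segments of $w_i$--faces, and ends of length at most $R_i$. Then its long sides are shorter than $\lambda m_i$.
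\end{enumerate}
These conditions pass to subdiagrams.

Form a complex $\mathcal K$ from $X$ by attaching a cone on each component of $Y$ and a disc along each $w_i$. For each $o_i$, attach also a $3$--cell between the cone on its circle and the disc given by (W4). Then $\pi_1\mathcal K=Q$.

\begin{lemma}\label{reduce}
A disc diagram can be replaced by a reduced one with the same boundary and no greater complexity. So can an annular diagram whose boundary words are nontrivial in $Q$, with the same conjugating element up to powers of a boundary word. The reduced spherical diagrams generate $\pi_2\mathcal K$.
\end{lemma}

\begin{proof}
We show how to lower the complexity. Cancel pairs of $G$--faces, and shorten main faces by homotopies in $Y$, which only add $G$--faces. If a main face runs round an output circle, split off that circle and use (W4).

Suppose that (R2) fails. By (Y3) and (Y1), the two long sides lift to one copy of $\wt Y$, compatibly with their maps to $Y$. By convexity the ends are homotopic in $X$ to paths in $Y$ which are no longer. Surgery along these paths replaces the main faces concerned by loops in $Y$ of smaller total length. If there were two faces, they merge. If there was one, the surface is cut in two along a loop lying in a cone. A sphere is then the sum of two cheaper spheres. In the other cases we keep the part containing the boundary. The loop cannot separate the boundary circles of an annulus, as these are nontrivial in $Q$.

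Suppose that (R3) fails. By (W3) the two faces have opposite orientations, so they are distinct. Insert along $p$ the diagram for $pq^{-1}$ and its mirror image, and cancel the two faces across $q$. This lowers the cost.

Each of these moves, apart from the cutting, is a homotopy in $\mathcal K$.
\end{proof}

\subsection{A counting Lemma}

For a reduced diagram $D$, let $W(x)$ be the sum of $|\partial D|$ and the lengths of all segments of size at least $x$. A \textit{chord} of a main face is a shortest path in $Y$ between two of its boundary vertices, drawn across the face. A segment or boundary arc is \textit{taut} if distances along it exceed distances in $D$ by at most $2$, even when one chord is added to $D$.

For a face $F$ other than a $G$--face, take four boundary vertices in cyclic order, and add the distances in $Y$, or in $\Omega_i$, between cyclically consecutive ones. Let $\varrho(F)$ be the largest such sum. Any two boundary vertices are then at distance at most $\varrho(F)/2$.

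\begin{lemma}\label{count}
There is a computable function $\Phi$ with the following property. Let $r\geq r_0$ and $R=\Phi(r,K)$. Let $D$ be a reduced diagram with at most $KW(R)$ edges, in which all segments but at most one are taut, and let $\partial D$ be cut into at most six arcs. Then there are numbers $\Delta\geq r$ and $t'$ with $C_G\Delta/\lambda^2\leq t'\leq R$, and a non-crossing family of bridges of length at most $\Delta$, as follows. Call a segment \emph{large} if its size is at least $t'$. Let $V$ be the total length of the large segments, and $W=W(t')+t'$.
\begin{enumerate}
\item All but $C\lambda W$ of the vertices of large segments and taut boundary arcs are attached to another large segment or boundary arc.
\item At most $\ell+C\lambda W$ vertices are attached to a given set of large segments and boundary arcs of total length $\ell$.
\item The sum of $\varrho(F)$ over the faces with a large segment is at most $V+C\lambda W$.
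\item Each large segment has length at most $C\lambda W$.
\item The bridges between two given large segments or boundary arcs form at most four groups. Each group lies in a quadrilateral whose ends are bridges, and which does not contain the faces carrying these segments.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $n=K/\lambda$, $t_0=r$ and $t_{l+1}=C_Gn^2\lambda^{-3}t_l2^{C_Gt_l}$. Let $\Phi(r,K)=t_{4n^2}$. For each interval $(t_l,t_{l+1})$, add the lengths of the segments whose size is in it to the perimeters of the faces whose perimeter is in it. These sums total at most $4KW(R)$. So for one of the intervals $(t,t')$ below $R$, the sum $b$ is at most $\lambda W/n$. Call the segments and faces counted in $b$ \textit{medium}.

A face with a large segment has at least $1/2\lambda$ segments of at least half its size. They are large or medium, which proves (4).

Remove from $D$ the faces of perimeter greater than $t$. Attach a collar of squares to each boundary cycle, to obtain a surface $\Sigma$. As sides, take the arcs of $\partial D$, the segments and gaps of size greater than $t$, and the remaining maximal arcs, which we call \textit{small}. Halve a side if it is alone on its circle. Taut sides are straight. Apply Lemma \ref{bridges}, with $\Delta=100nt$. The number of sides is $k\leq C(b/t+KW/t')$, so $k\Delta\leq C\lambda W$. This gives (2). Also at most $CKW/n=C\lambda W$ vertices of taut sides are unattached.

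By (Y4), the gaps of size greater than $t$ have total length at most $3\lambda(V+b)$. So at most $C\lambda W$ vertices are attached to these gaps, to medium segments or to medium faces. Any other small side is on a main face of perimeter at least $t'$, and maps into $Y_t$. By (Y5) and tautness, at most $2^{C_Gt}+C\Delta$ vertices of a given taut side are attached to the small sides of a given such face. The pairs consisting of a large segment or boundary arc and such a face, joined by a bridge, are the edges of a simple planar graph. So there are at most $CKW/t'$ pairs, and they account for at most $C\lambda W$ vertices. A large segment which is not taut is negligible by (4). This proves (1).

For (3), consider each of the four arcs in the definition of $\varrho(F)$. Replace the part between its first and last vertices on small sides by a chord. Thus $\varrho(F)$ is at most $4\cdot2^{C_Gt}$ plus the length of the sides of $F$ which are not small. There are at most $W/t'$ faces to consider.

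For (5), regard $D$ as lying on a sphere, and shrink the two given arcs to points. The bridges between them cut the sphere into lunes. At most four lunes contain one of the two faces or a component of the complement of $D$. Deleting them leaves the required groups.
\end{proof}

In the setting of Lemma \ref{count}, say that \textit{overlaps are small below $x$} if the following holds. Each quadrilateral in (5) between large segments of sizes $m\leq m'<x$ has long sides of length at most $2\lambda m$. The edges of a simple planar graph can be oriented with out-degree at most $3$. So in this case at most $C\lambda W$ vertices of such segments are attached to such segments. By (1) and (2),
\begin{equation}\label{star}
W(t')-W(x)\leq W(x)+C\lambda W.
\end{equation}
If there is a large segment then $W\leq2W(t')$, and if not then $W(t')=W(x)$. So $W(t')\leq3W(x)$ in either case. For $x=\infty$, inequality (\ref{star}) reads $V\leq|\partial D|+C\lambda W$.

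Suppose that some arcs of the boundary of a disc diagram are designated as taut. We \textit{cut it at width $R$} by choosing a maximal non-crossing family of paths of length at most $R$ between different designated arcs, with distinct pairs of endpoints. In each of the resulting \textit{regions}, any further such path has its endpoints at corners.

\begin{lemma}\label{thin}
Let $D$ be such a region, to which Lemma \ref{count} applies with small overlaps below $\infty$. Suppose that $\partial D$ consists of a taut arc $\gamma$, at most two other taut arcs, and ends of total length $d$. Suppose that at most $C\lambda W$ vertices of the other taut arcs are attached to large segments. Then $W(R)\leq C(d+R)$.
\end{lemma}

\begin{proof}
We work up to an error $C\lambda W+C(d+R)$. This covers the vertices attached to ends, and those of taut arcs attached to other taut arcs. So by (1) the other taut arcs are negligible. By tautness, at most $\varrho(F)/2+C\Delta$ vertices of $\gamma$ are attached to the large segments of a face $F$. Hence $|\gamma|\leq V/2$ up to the error, by (1) and (3). By (\ref{star}), $V\leq|\gamma|$ up to the error. Thus $W\leq C\lambda W+C(d+R)$.
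\end{proof}

\subsection{Cancellation Theorem}

A \textit{hard word} is the label of a hard path of some stage $j$ and length at most $2S_j$. A \textit{segment word} is a hard word, or the label of a reduced path of length at most $2m_i$ in some $\Omega_i$.

\begin{theorem}\label{cancellation}
Let $D$ be a reduced diagram of rank at most $i$.
\begin{enumerate}
\item[(a)] We have $W(R_i)\leq3|\partial D|$, and $D$ has at most $K_i|\partial D|$ edges.
\item[(b)] Let $D$ be a quadrilateral with taut long sides, one of them labelled by a hard word, and with ends of total length $d$. Then either the long sides have length at most $Cd$, or deleting at most $Cd$ from each of their ends leaves the long sides of a quadrilateral of $G$--faces whose ends have total length at most $d$.
\item[(c)] If $D$ is a disc with boundary $\sigma\beta^{-1}$, where $\sigma$ is a segment word, then $|\beta|\geq|\sigma|$. Thus segment words are geodesic in $Q$.
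\end{enumerate}
\end{theorem}

\begin{proof}
We first treat discs, by induction on complexity. By Lemma \ref{reduce}, we may use (c) for all disc diagrams of smaller complexity, reduced or not.

\medskip\noindent\textit{Tautness.} Suppose that a segment of $D$ has a shortcut, possibly using a chord. We may assume that the chord is shorter than both arcs of its face which it spans, since otherwise we can use one of those arcs instead. A minimal subarc with a shortcut forms a simple loop with it. If the loop uses the chord, it encloses only one part of the divided face, and bounds a diagram of smaller cost. If it does not, it bounds a diagram of smaller complexity unless it encloses all the faces. Only one simple loop does that, and only one segment can cover more than half of it. So all segments but at most one are taut. In a subdiagram of smaller cost, the same argument shows that every arc labelled by a segment word is taut.

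\medskip\noindent\textit{Proof of (a).} We first show that $D$ has at most $K_{-1}W(m_0)$ edges. Let $f$ be the number of $G$--faces, and $p$ the sum of $|\partial D|$ and the perimeters of the other faces. After suppressing vertices of valence two there are at most $3f+5p$ arcs. All but $p$ of the $G$--faces have at least $100$ arcs. So $f\leq2p$. Since $p\leq2W(m_0)$, the bound follows.

Suppose inductively that $l\leq i$ and that $D$ has at most $K_{l-1}W(m_l)$ edges. Apply Lemma \ref{count} with $r=r_l$ and $K=K_{l-1}$. Put $x=m_{l+1}$ if $l<i$, and $x=\infty$ if $l=i$. By (W1), a large segment of size less than $x$ lies on a main face or a $w_l$--face. We check that overlaps are small below $x$. The quadrilaterals concerned have smaller cost than $D$, so the theorem holds for them.

If both segments are main, use (b) and (R2). If just one is main, then by (b) and (Y3) the other long side reads a geodesic of some $M_j$, after deletion of at most $CC_G\Delta$ from each end. By (Y2) and (W1), what remains is shorter than $r_l$. If both are on $w_l$--faces, the quadrilateral has perimeter at most $5m_l$. By (a) it contains no face of rank $l$ or more, and its boundary is $l$--trivial. So (R3) applies.

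Now (\ref{star}) gives $W(m_l)\leq W(R_l)\leq W(t')\leq3W(x)$. Thus $D$ has at most $K_lW(x)$ edges. This continues the induction on $l$, and for $l=i$ it proves (a).

\medskip\noindent\textit{Proof of (b).} Let $\sigma$ be the hard side, of stage $j$. Suppose that $D$ has a face other than a $G$--face, and take $i$ to be its exact rank. Cut $D$ at width $R_i$. As above, Lemma \ref{count} applies to each region, with small overlaps below $\infty$.

Consider a quadrilateral between $\sigma$ and a large segment of size $m$. We argue as before, using (Y1) in place of (R2). Either its long sides have length at most $2\lambda m$, or the segment has stage $j$. In the second case $|\sigma|\leq2m\leq C\lambda W$ by Lemma \ref{count}(4). So in any case at most $C\lambda W$ vertices of $\sigma$ are attached to large segments. By Lemma \ref{thin}, each region has $W(R_i)\leq C(d+R_i)$.

Some region contains a segment of size at least $m_i\geq R_i/\lambda$. Hence $d\geq4R_i$, and each region has perimeter at most $Cd$. If there is only one region we are done. Otherwise delete the first and last regions. This leaves a quadrilateral whose ends have total length at most $2R_i\leq d/2$. Repeat, and sum the geometric series.

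\medskip\noindent\textit{Proof of (c).} Take a counterexample of the present complexity, with $|\sigma|$ and then $|\beta|$ least. Both sides are taut. Indeed a shortcut for $\beta$, or for a proper subarc of $\sigma$, would give a smaller counterexample. If $\sigma$ is hard, (b) with $d=0$ shows that $\sigma=\beta$ in $G$, which is impossible. If $\sigma$ lies in $\Omega_l$, then $|\partial D|\leq4m_l$. By (a) the boundary is $l$--trivial, contrary to (W2).

\medskip This completes the induction for discs. Segments are now known to be geodesic in $Q$, so they are taut in every diagram. The proof of (a) therefore applies also to annuli and spheres.
\end{proof}

\begin{corollary}\label{structure}
The group $Q$ is the fundamental group of a finite aspherical $2$--complex. The elements $x_1,x_2$ do not commute in $Q$. The centralizer $Z(u)$ of each nontrivial element $u$ is infinite cyclic and is its own normalizer. If the list has at least $k_G$ words, then $\chi(Q)\geq1$.
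\end{corollary}

\begin{proof}
By (a) and Lemma \ref{reduce}, $\pi_2\mathcal K=0$. For $i>k_G$, attaching the disc of $w_i$ together with its $3$--cell is an elementary expansion, by (W4). As $Y$ retracts by deformation to a finite graph, attaching the cones amounts to attaching finitely many discs. So $\mathcal K$ is homotopy equivalent to a finite $2$--complex, which is aspherical. In particular $Q$ is torsion-free. Counting cells gives the last assertion.

By (a), a word shorter than $m_0/3$ which is trivial in $Q$ is trivial in $G$. So $[x_1,x_2]\neq1$.

An element of $Z(u)$ gives a reduced annular diagram with both boundary circles labelled $u$. By (a), its rank and then its number of edges are bounded in terms of $|u|$. So $\langle u\rangle$ has finite index in $Z(u)$, which is therefore infinite cyclic. If $h\neq1$ normalizes $Z(u)$, then $h^2\in Z(u)$, so $h\in Z(h^2)=Z(u)$.
\end{proof}

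\subsection{Finding a new relator}

In this subsection we assume that the list is finite, say $w_1,\ldots,w_i$. Geodesics are now taken in the Cayley graph of $Q$, so they are taut in every diagram. For any $r>m_i$, Lemma \ref{count} applies to every reduced diagram, with $K=K_i$ and $R=\Phi(r,K_i)$. The large segments are main, and overlaps are small below $\infty$.

\begin{lemma}\label{axis}
Let $u\neq1$. A geodesic $\gamma$ with endpoints in a bounded neighbourhood of $\langle u\rangle$ lies in a bounded neighbourhood of $\langle u\rangle$. If its label is ShortLex least, it is $r$--repetitive for a bounded $r$. The bounds depend only on $u$ and the first neighbourhood.
\end{lemma}

\begin{proof}
Take $r>m_i$ greater than the distance by which $u$ moves the endpoints of $\gamma$. Form a reduced quadrilateral with long sides $\gamma$ and $u\gamma$, and cut it at width $R$. We claim that each region has $W\leq R/\lambda$. Suppose not, and work in that region up to an error $C\lambda W$.

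For a face $F$ with a large segment, let $I_F$ be the smallest interval of integers containing all $a$ for which $\gamma(a)$ is attached to a large segment of $F$. Define $I'_F$ similarly, using $u\gamma(a)$. Note that $|a-a'|\leq d(\gamma(a),u\gamma(a'))+r$. Applying the definition of $\varrho$ to the feet of the extreme bridges gives
\[|I_F|+|I'_F|+|I_F\mathbin{\triangle}I'_F|\leq\varrho(F)+C\Delta,\]
which also holds if an interval is empty. On the other hand, up to the error,
\[\sum\varrho(F)\leq V\leq|\partial D|\leq\sum(|I_F|+|I'_F|).\]
So all these are equalities up to the error, and the symmetric differences are negligible. Moreover, the total number of $a\in I'_F$ for which $u\gamma(a)$ is not attached to $F$ is negligible. It follows that for at least $W/5$ values of $a$, the vertices $\gamma(a)$ and $u\gamma(a)$ are attached to large segments $\sigma$ and $\sigma'$ of the same face.

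For a fixed face, $\sigma$ and $\sigma'$ move monotonically with $a$. So the pairs $(\sigma,\sigma')$ which occur are the edges of a bipartite forest, and the sum of their smaller sizes is at most $2V$. Hence some pair, with smaller size $m$, occurs for at least $m/10$ values of $a$. In the Cayley graph, $\sigma$ and $u^{-1}\sigma'$ then have subarcs of length at least $m/20$ whose endpoints are within $4\Delta$. By Theorem \ref{cancellation}(b), (Y3) and (Y1), they share a subpath which comes from the same path in $Y$. The boundary of the face extends to a label-preserving map $\iota$ from a component of $Y$ to the Cayley graph, and we have found a vertex $y$ with $\iota(y)=u^{-1}\iota(y)$. This contradiction proves the claim.

Thus $u$ moves each vertex $z$ of $\gamma$ a bounded distance. So $z^{-1}uz$ takes boundedly many values, and $z$ lies in a bounded neighbourhood of $Z(u)$. This proves the first assertion.

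The quotient of a bounded neighbourhood of $\langle u\rangle$ by $\langle u\rangle$ is a finite graph. If the second assertion failed, this graph would contain a uniformly recurrent bi-infinite path whose subwords are all ShortLex least and not forbidden. Cut the path at its returns to one vertex. This gives words $h_n$, drawn from a finite set, which commute in $Q$. Hence $h_nh_{n+1}\leq h_{n+1}h_n$ lexicographically, which is equivalent to $h_n^\infty\leq h_{n+1}^\infty$. By recurrence all the $h_n^\infty$ are equal. So the label is periodic, and does contain a forbidden word.
\end{proof}

\begin{lemma}\label{triangles}
For each $r$ there is $\delta$ such that every geodesic triangle with two $r$--repetitive sides is $\delta$--thin. Also, suppose that a quadrilateral has geodesic long sides $\alpha$ and $\gamma$, with $\alpha$ being $r$--repetitive, and ends of total length $d$. Then each subpath of $\gamma$ of length $C(d+\delta)$ comes within $\delta$ of $\alpha$.
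\end{lemma}

\begin{proof}
We may assume $r>m_i$. Cut a reduced diagram at width $R$. By Theorem \ref{cancellation}(b), (Y3) and (Y2), at most $CC_G\Delta$ vertices of a repetitive side are attached to any one large segment. So Lemma \ref{thin} bounds the perimeter of each region.
\end{proof}

\begin{lemma}\label{new}
Let $u,v$ be non-commuting elements of $Q$, and $x$ a generator. Then there are $w_{i+1}$, $r_{i+1}$ and $c_{i+1}$ satisfying (W1)--(W3), such that $x\in\langle u,v\rangle$ modulo $w_{i+1}$.
\end{lemma}

\begin{proof}
As $u$ does not normalize $Z(v)$, we can choose $y\in\{x^{-1},ux^{-1}\}$ with $yuy^{-1}\notin Z(v)$. Put $m=100/\lambda^2$ and let $N$ be large. Below, $O(1)$ means bounded independently of $N$. Put
\[g=u^{N_1}v^{N_2}u^{N_3}\cdots v^{N_m}y,\]
where the $l$-th power has length $(m+l)N+O(1)$ in $Q$. Killing $g$ puts $x$ in $\langle u,v\rangle$.

Represent the powers by ShortLex geodesics. We obtain a $g$--invariant line $\mathcal L$ made of syllables $A_l$, with $A_{l+m}=gA_l$, and short paths for $y$. By Lemma \ref{axis}, $A_l$ lies within $O(1)$ of an orbit of a conjugate $Z_l$ of $Z(u)$ or $Z(v)$. We have $Z_l\neq Z_{l+1}$, so these groups intersect trivially. By local finiteness, if $hA_l$ and $A_{l'}$ stay within $O(1)$ of each other for a sufficiently long but bounded distance, then $hZ_lh^{-1}=Z_{l'}$. In particular, consecutive syllables diverge within $O(1)$ of their corner.

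Consider two vertices within $O(1)$ of $\mathcal L$ and at most $3m$ syllables apart. We claim that every geodesic between them is at Hausdorff distance $O(1)$ from the corresponding part of $\mathcal L$, and that the ShortLex one is $O(1)$--repetitive. This follows by induction on the number of syllables. To add a syllable, use the thin triangle given by Lemma \ref{triangles} and the divergence at the corner, and then use Lemma \ref{axis}.

By the second part of Lemma \ref{triangles}, there is a constant $\rho$ with the following property for large $N$. Whenever $z$ is within $\rho$ of $\mathcal L$, each geodesic from $z$ to $gz$ has a vertex $z'$ in its middle third within $\rho$ of $\mathcal L$. Choose such a $z$ to minimize $d(z,gz)$, and let $w=w_{i+1}$ be the ShortLex word for $z^{-1}gz$. By minimality, the line labelled by the powers of $w$ is geodesic from $z'$ to $gz'$, as well as from $z$ to $gz$. So its subpaths of length at most $|w|/3$ are geodesic, which gives (W2). It is $O(1)$--repetitive, so we can take $r_{i+1}$ and $R_{i+1}$ to be $O(1)$. Then (W1) holds for large $N$.

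In (W3), the relation $p\alpha p'=\beta$ holds in $Q$. Lift $\alpha$ and $\beta$ to this line, starting at $z_\alpha$ and $z_\beta$, and put $h=z_\beta pz_\alpha^{-1}$. By Lemma \ref{triangles}, $h\alpha$ and $\beta$ are at Hausdorff distance $O(1)$. They follow at least twenty syllables. For a syllable $A_l$ near the middle of $\alpha$, the path $hA_l$ cannot have long overlaps with two consecutive syllables, and the same holds with $h^{-1}$ and $\beta$. So the endpoints of $hA_l$ are within $O(1)$ of those of some $A_{l'}$. Comparing lengths gives $l'\equiv l$ modulo $m$.

Apply this to two consecutive syllables. We see that $\alpha$ and $\beta$ run in the same direction, and that some $g^{-e}h$ normalizes both $Z_l$ and $Z_{l+1}$. By Corollary \ref{structure}, $h=g^e$. So $p$ equals in $Q$ the label $q$ of the part of the line from $z_\beta$ to $g^ez_\alpha$. There are finitely many choices of $\alpha,\beta,p,p'$. We take $c_{i+1}$ greater than the costs of diagrams for the resulting words $pq^{-1}$.
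\end{proof}

\section{The monster and some consequences}\label{monster}

\begin{theorem}\label{main}
There is a finite aspherical $2$--complex whose fundamental group $Q$ is a torsion-free Tarski monster.
\end{theorem}

\begin{proof}
We describe the program $\Pi$. By Kleene's recursion theorem it may use its own text. So it can compute the least permissible $j_0$ and any finite part of $Y$. There is no circularity here, since stage $j$ of $Y$ depends only on that text and the first $j$ steps of the run.

The program lists all triples $(u,v,x)$, where $u,v$ are words and $x$ is a generator of $G$, starting with the $k_G$ triples $(x_1,x_2,x)$. It treats them in turn. Suppose that it has so far accepted $w_1,\ldots,w_i$. For the next triple it searches simultaneously for the following two things.
\begin{enumerate}
\item A derivation of $[u,v]=1$ from the relators of $G$, loops in $Y$, and $w_1,\ldots,w_i$.
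\item Data $w_{i+1},r_{i+1},c_{i+1}$ satisfying (W1)--(W3), together with the diagrams required in (W3), and a derivation showing that $x\in\langle u,v\rangle$ once $w_{i+1}$ is added. If $i\geq k_G$, the data must also include a nonempty cyclically reduced word $o_{i+1}$ in $x_1,x_2$, with an expression as in (W4).
\end{enumerate}
Each candidate can be checked in finite time. If the program finds (1), it moves on. If it finds (2), it accepts $w_{i+1}$, prints $o_{i+1}$ if there is one, and moves on.

Whatever happens, the accepted list satisfies (W1)--(W4). So Theorem \ref{cancellation} and Corollary \ref{structure} apply to the resulting group $Q$. In particular each of the first $k_G$ triples, if its search ends, contributes a word.

We claim that every search ends. Suppose that the search for $(u,v,x)$ does not. Then the list is finite, and $u,v$ do not commute in $Q$. Lemma \ref{new} supplies all the data in (2) except $o_{i+1}$.

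If $i\geq k_G$, then $x_1,x_2$ generate $Q$, so $w_{i+1}$ equals a word $w'$ in them. Since $\chi(Q)\geq1$, some nonempty reduced word $\zeta$ in $x_1,x_2$ is trivial in $Q$. For any word $f$ in $x_1,x_2$, the word $w'f\zeta f^{-1}$ has an expression of the form in (W4), with cost independent of $f$. If $w'$ is freely trivial we first replace it by $\zeta$. Then $f$ can be chosen to make the cyclic reduction arbitrarily long, and this gives $o_{i+1}$. So the search does end, a contradiction.

It follows that any two non-commuting elements generate $Q$. Hence a nontrivial proper subgroup is abelian, and lies in the centralizer of a nontrivial element. By Corollary \ref{structure} it is infinite cyclic, $Q$ is non-abelian, and $Q$ is the fundamental group of a finite aspherical $2$--complex.
\end{proof}

\begin{corollary}\label{cor}
The group $Q$ is finitely presented, slender and simple, and is not virtually polycyclic. It is non-amenable and has no non-cyclic free subgroup.
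\end{corollary}

\begin{proof}
If $\langle u\rangle$ were a nontrivial proper normal subgroup, then $Q$ would normalize $Z(u)$ and so be cyclic. Thus $Q$ is infinite and simple, and so is not virtually polycyclic. An infinite amenable group with a finite classifying space has Euler characteristic zero \cite{cg}, whereas $\chi(Q)\geq1$. The other assertions are immediate.
\end{proof}

Being finitely presented and simple, $Q$ has solvable word problem. We have not estimated the size of its presentation, which is certainly enormous.

The infinite order of elements is used in two places. Forbidden powers keep the new relators away from the later stages of $Y$, and long syllables keep each new relator from overlapping itself. In a group of bounded exponent neither device is available, and the labels of $Y$ would have to avoid powers of one fixed exponent. Lemma \ref{shades} does not give this. So we leave the following open.

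\begin{question}
Is there an infinite finitely presented group in which all nontrivial proper subgroups have the same prime order?
\end{question}

\end{document}
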